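\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\numberwithin{equation}{section}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mat}{\mathbf}
\newcommand{\T}{\mathsf{T}}
\newcommand{\wh}{\widehat}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A universality principle for polynomials]{A universality principle for polynomials in elliptic and deterministic matrices}
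\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider an arbitrary noncommutative polynomial in independent $N\times N$ elliptic random matrices, their adjoints, and deterministic matrices. The random entries have finite variance and bounded densities, and Wigner and iid matrices are included. The deterministic matrices are only assumed to have bounded normalized Hilbert--Schmidt norm. We prove that, almost surely, the empirical spectral distribution is asymptotically independent of the distribution of the entries. This extends the universality principle of Tao and Vu from sums to all polynomials. It holds even when the least singular value is exponentially small and Girko's Hermitization gives the wrong answer, and in this generality it is false for entries with an atom.

We also obtain a necessary and sufficient condition for convergence to the Brown measure, a sharp bound for the distance to the Brown measure, and a least singular value bound.
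\end{abstract}
\maketitle

\section{Introduction}

Let $T$ be an $N\times N$ matrix with eigenvalues $\lambda_1(T),\ldots,\lambda_N(T)$ and singular values $s_1(T)\ge\cdots\ge s_N(T)$. Its \emph{empirical spectral measure} and its \emph{singular value measure} are
$$\mu_T:=\frac1N\sum_{i=1}^N\delta_{\lambda_i(T)},\qquad \nu_T:=\frac1N\sum_{i=1}^N\delta_{s_i(T)}.$$
We write $\|T\|$ for the spectral norm and $\|T\|_2$ for the Hilbert--Schmidt norm.

If $Y_N$ has iid entries with mean zero and unit variance, the circular law states that $\mu_{Y_N/\sqrt N}$ converges to the uniform measure on the unit disk. After work of Girko \cite{G}, Bai \cite{Bai} and many others, Tao and Vu proved it in this generality as a consequence of the following \emph{universality principle}.

\begin{theorem}[Tao--Vu, \cite{TV}]\label{thm:TV}
Let $Y_N$ and $\tilde Y_N$ have iid entries, drawn from two fixed distributions with mean zero and unit variance. Let $A_N$ be deterministic with $\|A_N\|_2^2=O(N)$. Then $\mu_{A_N+Y_N/\sqrt N}-\mu_{A_N+\tilde Y_N/\sqrt N}$ converges to zero in probability.
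\end{theorem}

Nothing is assumed here about the structure of $A_N$. Nonlinear models have been studied under more restrictive assumptions. Products of iid matrices were treated in \cite{GT,OS}. O'Rourke, Renfrew, Soshnikov and Vu \cite{ORSV} showed that the same limit, a power of the circular law, appears for products of elliptic matrices with low rank deterministic perturbations, and for the product of two Wigner matrices.

For a general polynomial, Belinschi, \'Sniady and Speicher \cite{BSS} conjectured convergence to the Brown measure of the free limit. Cook, Guionnet and Husson \cite{CGH} proved this for quadratic polynomials in Ginibre matrices, and Han \cite{H1} removed the restriction on the degree. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CKMYZ} settled the case of all polynomials in GUE matrices. For non-Gaussian entries the following is known.

\begin{theorem}[Han, \cite{H2}]\label{thm:Han}
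The empirical spectral measure of a polynomial in independent Wigner matrices, or in independent iid matrices and their adjoints, converges in probability to the Brown measure of its free limit, provided the entries have bounded densities and $2+\eps$ finite moments.
\end{theorem}

These convergence theorems concern polynomials in random matrices alone. Deterministic matrices change the problem. If $T_N$ is a polynomial in random and deterministic matrices, the least singular value of $T_N-z$ can be exponentially small for all $z$ in an open set, and the limit of $\mu_{T_N}$ need not be the Brown measure (Section \ref{sec:free}). One therefore cannot prove that the small singular values are negligible. We prove instead that their contribution to the logarithmic determinant is itself universal.

\section{New results}

\begin{definition}[Real elliptic random matrix]
Let $(y_{ij})_{i,j\ge1}$ be a real random array. Assume the pairs $(y_{ij},y_{ji})$, $i<j$, are copies of $(\xi_1,\xi_2)$, the $y_{ii}$ are copies of $\zeta$, and all of these are independent. We call $Y_N=(y_{ij})_{i,j\le N}$ a \emph{real elliptic random matrix} with atom variables $(\xi_1,\xi_2),\zeta$ and \emph{correlation} $\rho:=\E[\xi_1\xi_2]$.
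\end{definition}

\begin{assumption}\label{ass}
The atom variables satisfy the following conditions.
\begin{enumerate}[(i)]
\item $\xi_1,\xi_2,\zeta$ have mean zero, $\E\xi_1^2=\E\xi_2^2=1$, and $\E\zeta^2<\infty$.
\item If $|\rho|<1$, then $(\xi_1,\xi_2)$ has a bounded density on $\R^2$. If $|\rho|=1$, so that $\xi_2=\rho\xi_1$, then $\xi_1$ has a bounded density on $\R$.
\item If $\rho>-1$, then $\zeta$ has a bounded density. If $\rho=-1$, then $\zeta=0$.
\end{enumerate}
\end{assumption}

An \emph{elliptic tuple} is a tuple $\mat X_N=N^{-1/2}(Y_{N,1},\ldots,Y_{N,m})$ of independent real elliptic random matrices which satisfy Assumption \ref{ass}. We denote their correlations by $\rho_1,\ldots,\rho_m\in[-1,1]$. Let $\mat A_N=(A_{N,1},\ldots,A_{N,l})$ be deterministic complex $N\times N$ matrices with
\begin{equation}\label{eq:HS}
\sup_N\max_j\frac1N\|A_{N,j}\|_2^2<\infty.
\end{equation}
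Throughout, $P$ is a fixed polynomial with complex coefficients in the noncommuting variables $x_i,x_i^\T,a_j$. For a tuple $\mat B$ of matrices, $P(\mat B,\mat A_N)$ is obtained by substituting $B_i$, its transpose $B_i^\T$, and $A_{N,j}$. Adjoints of the $A_{N,j}$ can be included in $\mat A_N$. Since the coefficients are complex, this setting covers complex iid and Hermitian Wigner matrices with independent real and imaginary parts, together with their adjoints.

Our main result is the analogue of Theorem \ref{thm:TV} for every polynomial.

\begin{theorem}[Universality principle]\label{thm:main}
Let $\mat X_N$ and $\tilde{\mat X}_N$ be elliptic tuples with the same correlations, and let $\mat A_N$ satisfy \eqref{eq:HS}. Then, for every polynomial $P$, almost surely
$$\mu_{P(\mat X_N,\mat A_N)}-\mu_{P(\tilde{\mat X}_N,\mat A_N)}\longrightarrow0\quad\text{weakly as }N\to\infty.$$
\end{theorem}

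We next determine when the limit is the one predicted by free probability. For an element $t$ of a von Neumann algebra with a faithful normal tracial state $\varphi$, the \emph{Brown measure} $\mu_t$ is the probability measure with $\int\log|w-z|\,d\mu_t(w)=\varphi(\log|t-z|)$ for all $z$; see \cite{Br}. We say that $\mat A_N$ \emph{converges} to a tuple $a$ in such an algebra if, after a perturbation of rank $o(N)$, it is uniformly bounded in norm and converges to $a$ in $*$-moments. In that case we put
$$y_i:=\alpha_ic_i+\beta_ic_i^*,\qquad \alpha_i,\beta_i\in\R,\quad\alpha_i^2+\beta_i^2=1,\quad2\alpha_i\beta_i=\rho_i,$$
where $c_1,\ldots,c_m$ is a free circular family, free from $a$. In $P(y,a)$ we substitute $y_i^*$ for $x_i^\T$.

A sequence of matrices $T_N$ is \emph{convergent} along a subsequence if, along it, $\mu_{T_N}$ and each $\nu_{T_N-z}$ converge weakly to probability measures $\mu$ and $\nu_z$. Its \emph{defect} along that subsequence is
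\begin{equation}\label{eq:defect}
\Delta(z):=\int\log x\,d\nu_z(x)-\int\log|w-z|\,d\mu(w).
\end{equation}
For the sequences considered here, $0\le\Delta<\infty$ almost everywhere (Lemma \ref{lem:tame}). We call $T_N$ \emph{stable} if all of its defects vanish almost everywhere. This says exactly that Girko's Hermitization gives the right answer. Normal matrices, for example, are stable.

A tuple $\mat B_N$ of $m$ complex matrices has \emph{the symmetries of} $\mat X_N$ if $B_{N,i}^\T=\rho_iB_{N,i}$ whenever $|\rho_i|=1$. A sequence of such tuples is \emph{admissible} if it also satisfies the bound \eqref{eq:HS}.

\begin{theorem}\label{thm:brown}
Let $\mat X_N$ be an elliptic tuple. Assume $\mat A_N$ satisfies \eqref{eq:HS} and converges to $a$.
\begin{enumerate}[(i)]
\item $\mu_{P(\mat X_N,\mat A_N)}$ converges almost surely to $\mu_{P(y,a)}$ if and only if $P(\mat B_N,\mat A_N)$ is stable for at least one deterministic admissible sequence $\mat B_N$.
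\item Suppose $P$ has degree $d\ge1$ in the variables $x_i,x_i^\T$, and let $P_d$ be its part of degree $d$ in these variables. Almost surely, every weak limit point $\mu$ of $\mu_{P(\mat X_N,\mat A_N)}$ satisfies
$$\sup_{E\subset\C\text{ Borel}}|\mu(E)-\mu_{P(y,a)}(E)|\le\mu_{P_d(y,a)}(\{0\}).$$
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
In the setting of Theorem \ref{thm:brown}, $\mu_{P(\mat X_N,\mat A_N)}$ converges almost surely to $\mu_{P(y,a)}$ in each of the following cases.
\begin{enumerate}[(i)]
\item The matrices $P(0,\mat A_N)$ are normal.
\item $P_d$ does not involve the variables $a_j$, and $P_d(y)\neq0$.
\end{enumerate}
\end{corollary}

Case (i) includes all polynomials without deterministic matrices, and all polynomials in which every monomial has a random factor. Case (ii) includes
$$A_{N,1}+Q(\mat X_N)\qquad\text{and}\qquad(X_{N,1}+A_{N,1})\cdots(X_{N,m}+A_{N,m})$$
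for any $Q$ with $Q(y)$ not a scalar. The deterministic matrices may be non-normal and of full rank, and any of the random matrices may be symmetric or skew-symmetric.

Our method also shows that a random point is polynomially well conditioned as soon as some deterministic point is.

\begin{theorem}[Least singular value bound]\label{thm:lsv}
Let $\mat X_N$ be an elliptic tuple and $\alpha,\beta>0$. Let $\mat A_N,\mat B_N$ be deterministic tuples of matrices of norm at most $N^\alpha$, where $\mat B_N$ has the symmetries of $\mat X_N$. If $s_N(P(\mat B_N,\mat A_N))\ge N^{-\alpha}$, then there is a constant $C$ such that
$$\Prob\big(s_N(P(\mat X_N,\mat A_N))\le N^{-C}\big)=O(N^{-\beta}).$$
\end{theorem}

\begin{remark}
Theorem \ref{thm:TV} and the results of \cite{ORSV} allow discrete entries, but Theorem \ref{thm:main} needs some continuity assumption. Suppose $\xi_1$ has an atom at $b$. With $P=a_1+a_2x_1a_3$ and rank one matrices $A_{N,2},A_{N,3}$, we can arrange that $P(\mat X_N,\mat A_N)$ is a nilpotent Jordan block with $(y_{12}-b)/\sqrt N$ added in the lower left corner. With positive probability its spectral measure is $\delta_0$ for all $N$. For Gaussian entries the limit is uniform on the unit circle. We do not address whether Theorem \ref{thm:brown}(ii) holds for discrete entries.
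\end{remark}

\subsection{Overview and outline}
In Section \ref{sec:deduce} we deduce Theorems \ref{thm:main} and \ref{thm:brown} from the following statement.

\begin{theorem}[A random point minimizes the defect]\label{thm:key}
Let $\mat X_N$ be an elliptic tuple and let $\mat A_N$ satisfy \eqref{eq:HS}. Almost surely, the following holds for all admissible sequences $\mat B_N$ simultaneously. If $P(\mat X_N,\mat A_N)$ and $P(\mat B_N,\mat A_N)$ are convergent along a common subsequence, with defects $\Delta$ and $\Delta'$, then $\Delta\le\Delta'$ almost everywhere.
\end{theorem}

By linearization, $\det(P-z)$ becomes the determinant $f(S)$ of an affine function of one symmetric matrix $S$. The proof then has two parts. The first is deterministic (Sections \ref{sec:pencils} and \ref{sec:lsv}): the product of the $r$ smallest singular values at any point can essentially be reproduced within rank $O(r)$ of any other point. The second is probabilistic (Section \ref{sec:random}): at a random point, no bounded perturbation of rank $r$ increases $|f|$ by more than a factor $(2N/r)^{O(r)}$. We combine the two in Section \ref{sec:complete}, where Theorem \ref{thm:lsv} is also proved.

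For pencils with scalar coefficients, Han \cite{H1,H2} reduced to irreducible blocks, and in \cite{H2} controlled the inverse by logarithmic derivatives of the determinant. Section \ref{sec:lsv} has a similar plan, with irreducibility understood quantitatively and modulo bounded rank. Lemma \ref{lem:scale} is a finite-dimensional, symmetric version of an idea from robust control, the exactness of the scaling bound for an enlarged structured singular value; see \cite{BGH} and the references there.

\subsection{A remark from free probability}\label{sec:free}
The Brown measure can fail to be the limit. Let $A_{N,1}$ project onto the first $\lfloor N/2\rfloor$ coordinates, let $A_{N,2}$ be a nilpotent Jordan block on the other coordinates, and take $P=a_1x_1a_1+a_2$. Half of the eigenvalues are zero. Since a Jordan block converges in $*$-moments to a Haar unitary, the Brown measure puts this half on the unit circle. Here $\mu_{P_1(y,a)}(\{0\})=1/2$, so Theorem \ref{thm:brown}(ii) is sharp.

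\subsection{Notation}
We write $C,c$ for positive constants which may change from line to line. In Sections \ref{sec:pencils} and \ref{sec:lsv} they depend only on the order $k$ defined below, and never on the size of a matrix. The letter $M$ denotes a number with $M\ge2$. Identity matrices are written $1$, and $s_j(T)=0$ if $j$ exceeds the size of $T$.

Let $\Sym_n$ be the space of complex symmetric $n\times n$ matrices. For an $n\times n$ matrix $Z$, put $\wh Z:=I_k\otimes Z$. We identify $v\in\C^k\otimes\C^n$ with an $n\times k$ matrix, so that $\wh Zv=Zv$, while $v^*w$ and $v^\T w$ are $k\times k$ matrices. The Euclidean norm is $|v|$. A $k\times k$ matrix written on the left acts on the first tensor factor. A subspace $E\subset\C^k$ is identified with its orthogonal projection, and is \emph{proper} if $E\ne0,\C^k$.

The letter $\Pi$ always denotes a \emph{real} orthogonal projection on $\C^n$. Any subspace of $\C^k\otimes\C^n$ of dimension $r$ is annihilated by $\wh\Pi$ for some $\Pi$ of corank at most $2kr$: remove the real and imaginary parts of the columns of a basis.

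Finally, $\pi_r(T)$ is the product of $\min(1,s)$ over the $r$ smallest singular values $s$ of $T$. Horn's inequality for products of singular values gives $\pi_r(TT')\ge\pi_r(T)\pi_r(T')$.

\section{Proof of Theorems \ref{thm:main} and \ref{thm:brown}}\label{sec:deduce}

Call a sequence $T_N$ of square matrices of size $O(N)$ \emph{tame} if $\sum_js_j(T_N)^\theta=O(N)$ for some $\theta>0$. Sums, products and block matrices of tame sequences are tame, by the inequalities $s_{i+j-1}(T+T')\le s_i(T)+s_j(T')$ and $s_{i+j-1}(TT')\le s_i(T)s_j(T')$. Hence $P(\mat B_N,\mat A_N)$ is tame whenever $\mat B_N$ is admissible. By the law of large numbers, an elliptic tuple is almost surely admissible.

\begin{lemma}\label{lem:tame}
Let $T_N$ be a tame sequence of $N\times N$ matrices. Every subsequence has a further subsequence along which $T_N$ is convergent and, for almost every $z$, the logarithm is $\nu_z$-integrable and
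\begin{equation}\label{eq:defect2}
\Delta(z)=-\lim_{\eps\to0}\lim_{N\to\infty}\frac1N\log\pi_{\lceil\eps N\rceil}(T_N-z)\in[0,\infty).
\end{equation}
\end{lemma}
\begin{proof}
By Weyl's inequality, $\mu_{T_N}$ has a bounded moment of some positive order, as does $\nu_{T_N-z}$. Singular values are Lipschitz in $z$, so we can extract a convergent subsequence. Weak convergence with such a moment bound implies convergence of the logarithmic potentials in $L^1_{\rm loc}$. Along a further subsequence, $N^{-1}\log|\det(T_N-z)|$ therefore tends to the finite number $u(z):=\int\log|w-z|\,d\mu(w)$ for almost every $z$.

For such $z$ we have $\int\log\max(x,\eta)\,d\nu_z\ge u(z)$ for all $\eta>0$, so the logarithm is integrable. If $q$ is the quantile function of $\nu_z$, then
$$\frac1N\log\frac{|\det(T_N-z)|}{\pi_{\lceil\eps N\rceil}(T_N-z)}\longrightarrow\int_\eps^1\log q+\int_0^\eps\log^+q.$$
Letting $\eps\to0$ gives \eqref{eq:defect2}.
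\end{proof}

The next lemma is standard. Its proof is in Appendix \ref{app}.

\begin{lemma}\label{lem:sv}
In the setting of Theorem \ref{thm:main}, almost surely, for every $P$, the L\'evy distance between $\nu_{P(\mat X_N,\mat A_N)}$ and $\nu_{P(\tilde{\mat X}_N,\mat A_N)}$ tends to zero. If $\mat A_N$ converges to $a$, both measures converge to the distribution of $|P(y,a)|$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix an outcome for which both tuples are admissible, Lemma \ref{lem:sv} holds, and Theorem \ref{thm:key} holds for each tuple. Any subsequence has a further subsequence along which both polynomials are convergent. By Lemma \ref{lem:sv} they have the same measures $\nu_z$. By Theorem \ref{thm:key}, applied in both directions, they have the same defect. By \eqref{eq:defect}, the two limiting spectral measures have the same potential almost everywhere, so they are equal.
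\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:brown}]
By Lemma \ref{lem:sv}, the defect of $P(\mat X_N,\mat A_N)$ along a subsequence with limit $\mu$ is the logarithmic potential of $\mu_{P(y,a)}-\mu$. If a stable substitution exists, Theorem \ref{thm:key} shows that this defect vanishes. Conversely, if convergence holds, a typical realization of $\mat X_N$ is a stable substitution. This proves (i).

For (ii), apply Theorem \ref{thm:key} also to the polynomials $P(tx,a)$. By Fubini's theorem, almost surely its conclusion holds for almost every $t$ on each circle $|t|=j$, $j\in\mathbb N$. Fix such a $t$ and a limit point $\mu$. Refine the subsequence so that $P(\mat X_N,\mat A_N)$ and $P(t\mat X_N,\mat A_N)$ are both convergent, the latter with limit $\mu^t$. The sequences $t\mat X_N$ and $t^{-1}\mat X_N$ are admissible, so the two defects agree. Hence
$$\mu_{P(y,a)}-\mu=\mu_{P(ty,a)}-\mu^t\le\mu_{P(ty,a)}.$$
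Fix $R>\|P(y,a)\|$. The distance in (ii) is then at most $\mu_{P(ty,a)}(|w|\le R)$.

Let $T(s):=s^dP(y/s,a)$. This is a polynomial in $s$ with $T(0)=P_d(y,a)$. Put $K:=1+\max_{|s|\le1}\|T(s)\|$ and $\eps:=Rj^{-d}$, with $j$ so large that $\eps<1$. For $s=1/t$,
$$\mu_{P(ty,a)}(|w|\le R)=\mu_{T(s)}(|w|\le\eps)\le h(s):=\int\frac{\log K-\log\max(|w|,\eps)}{\log K-\log\eps}\,d\mu_{T(s)}(w).$$
The integral of $\log\max(|w|,\eps)$ is the average of $\varphi(\log|T(s)-z|)$ over $|z|=\eps$, which is subharmonic in $s$ by \cite{Br}. So the average of $h$ over $|s|=1/j$ is at most $h(0)$. As $j\to\infty$, dominated convergence gives $h(0)\to\mu_{P_d(y,a)}(\{0\})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
In case (i), take $\mat B_N=0$. In case (ii), $P_d(y)^*P_d(y)$ is a nonconstant self-adjoint polynomial in free semicircular elements. Its distribution function is H\"older continuous \cite{BM}. Thus $\varphi(\log|P_d(y)|)>-\infty$, and $\mu_{P_d(y)}$ has no atom at zero.
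\end{proof}

\section{Determinants of linear pencils}\label{sec:pencils}

A \emph{pencil of order $k$} is a function on $\Sym_n$, with values in square matrices, of the form
$$L(S)=D_0+D_1\wh SD_2.$$
It is \emph{$M$-bounded} if $\|D_1\|,\|D_2\|\le M$; there is no condition on $D_0$. We call $f=\det L$ a \emph{determinant of order $k$}. Orders add under multiplication. They are preserved by translations, dilations and restriction to principal blocks. The polynomial $\zeta\mapsto f(S+\zeta Z)$ has degree at most $k\rank Z$.

All perturbations $Z$ below belong to $\Sym_n$. We say $f$ is \emph{$\delta$-clear at $S$} if $f(S+Z)\ne0$ whenever $\|Z\|\le\delta$, and we put
$$f_r(S):=\max\{|f(S+Z)|:\rank Z\le r,\ \|Z\|\le1\}.$$

\subsection{Elementary estimates}

\begin{lemma}\label{lem:basic}
Let $f$ be a determinant of order $k$, $S\in\Sym_n$ and $\delta>0$.
\begin{enumerate}[(i)]
\item If $t\ge1$, $\rank Z\le r$ and $\|Z\|_2^2\le rt^2\delta^2$, then
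$$|f(S+Z)|\le(2t)^{kr}\max\{|f(S+Z')|:\rank Z'\le r,\ \|Z'\|\le\delta\}.$$
\item If $f$ is $\delta$-clear at $S$, then $|f(S+Z)|\le(1+\|Z\|/\delta)^{k\rank Z}|f(S)|$.
\item If $f(S)\ne0$ and $f_{4k}(S)\le H|f(S)|$, then $f$ is $\frac1{3H}$-clear at $S$.
\item If $f\not\equiv0$, there is $S_*$ with $\|S_*-S\|\le\delta$ at which $f$ is $c\delta$-clear.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) By Takagi's factorization, $Z=\sum_{j\le r}s_ju_ju_j^\T$ with orthonormal $u_j$. The polynomial $f(S+\sum\zeta_ju_ju_j^\T)$ has degree at most $k$ in each variable. Its value at $(s_j)$ is thus at most $\prod\max(1,s_j/\delta)^k$ times its maximum on the polydisk of radius $\delta$. By the arithmetic-geometric mean inequality, the product is at most $(1+t^2)^{kr/2}$.

(ii) All roots of $\zeta\mapsto f(S+\zeta Z)$ have modulus larger than $\delta/\|Z\|$.

(iii) Suppose $L(S+Z)v=0$ with $v\ne0$. Choose $\Pi$ of corank at most $2k$ with $\wh\Pi D_2v=0$, and put $Z':=Z-\Pi Z\Pi$. Then $f(S+Z')=0$ and $\rank Z'\le4k$. Jensen's formula for $\zeta\mapsto f(S+\zeta Z'/\|Z'\|)$ gives $1/H\le\|Z'\|\le2\|Z\|$.

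(iv) Let $Z_*$ maximize $|f(S+Z)|e^{-\|Z\|_2^2}$, and let $s=\|Z_*\|$. Replace the largest Takagi coefficient of $Z_*$ by a variable $\zeta$. This gives a polynomial $p(\zeta)$ of degree at most $k$. If $s>1$, then
$$|p(s)|\le s^k\max_{|\zeta|=1}|p(\zeta)|\le s^ke^{1-s^2}|p(s)|.$$
Hence $s\le C$. If $\rank Z\le4k$ and $\|Z\|\le1$, it follows that $\|Z_*+Z\|_2^2\le\|Z_*\|_2^2+C$. So $f_{4k}(S+Z_*)\le C|f(S+Z_*)|$, and $f$ is $c$-clear at $S+Z_*$ by (iii). A dilation gives the claim for every $\delta$.
\end{proof}

Suppose $T$ has at most $r$ singular values below $1/M$. Raising them to $1/M$ gives a matrix $T+K$ with $\rank K\le r$, $\|K\|\le1/M$ and $\|(T+K)^{-1}\|\le M$. We call $K$ the \emph{lift} of $T$. Note that
\begin{equation}\label{eq:lift}
\pi_r(T)\le\frac{|\det T|}{|\det(T+K)|}\le M^r\pi_r(T).
\end{equation}

\begin{lemma}[Rank reduction]\label{lem:rank}
Let $L$ be $M$-bounded, and assume $L(S)$ has at most $r$ singular values below $1/M$. If $\|Z\|\le M^{-3}/4$, there are $Z'$ and $T$ with
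$$L(S+Z')=TL(S+Z),\quad\rank Z'\le4kr,\quad\|Z'\|\le2\|Z\|,\quad\|T-1\|\le\tfrac12.$$
\end{lemma}
\begin{proof}
Let $K$ be the lift of $L(S)$ and put $R:=(L(S+Z)+K)^{-1}$, so $\|R\|\le2M$. Choose $\Pi$ of corank at most $2kr$ with $\wh\Pi D_2RK=0$. Set $Z':=Z-\Pi Z\Pi$ and $T:=1-D_1\wh\Pi\wh Z\wh\Pi D_2R$. Then $TK=K$ and $T(L(S+Z)+K)=L(S+Z')+K$. Subtract.
\end{proof}

\subsection{Scaling}
Let $R$ be an operator on $\C^k\otimes\C^n$. Call a vector $e$ \emph{isotropic} if the $k\times k$ matrix $(Re)^\T e$ is symmetric. This is a system of fewer than $k^2$ homogeneous quadratic equations. Every subspace of dimension larger than $k^2$ therefore contains a nonzero isotropic vector.

\begin{lemma}\label{lem:scale}
Assume $\det(1-R\wh Z)$ is $3$-clear at $0$, and let $e_0\neq0$ be isotropic. There is a nonzero positive semidefinite $k\times k$ matrix $Q$ such that $|QRe|\le|Qe|$ for $e=e_0$, and for all $e$ in a subspace of codimension at most $9k^2$.
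\end{lemma}
\begin{proof}
Write $v=Re$, $v'=Re'$ and $H(e):=e^*e-v^*v$. We first show that $H(e)$ has a positive eigenvalue whenever $e\ne0$ is isotropic. Otherwise $e^*e\le v^*v$. Then $T:=ev^+$, with $v^+$ the pseudoinverse, is a contraction with $Tv=e$. The matrix $(vv^+)^\T T=(v^+)^\T(v^\T e)v^+$ is symmetric, and $T^\T v=(vv^+)^\T e$. Hence
$$Z:=T+T^\T-(vv^+)^\T T$$
is symmetric, $\|Z\|\le3$, and $Zv=e$. This gives $(1-\wh ZR)e=0$, a contradiction.

Call $e,e'$ \emph{unrelated} if $e^*e'$, $v^*v'$, $v^\T e'$ and $e^\T v'$ all vanish. For fixed $e$ these are $4k^2$ linear conditions on $e'$. For unrelated vectors, $H(e+e')=H(e)+H(e')$, and the sum is isotropic if both vectors are.

Let $\mathcal C$ be the closed cone of isotropic vectors unrelated to $e_0$. Minimize $\|(H(e_0)+H(e))_+\|_2^2$ over $e\in\mathcal C$, where the subscript denotes the positive part. By the first paragraph and compactness of the unit sphere, this function tends to infinity with $|e|$. So it has a minimizer $e_1$, and $\Gamma:=H(e_0+e_1)_+$ is nonzero.

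The gradient of $X\mapsto\|X_+\|_2^2$ is $2X_+$. Rescaling $e_1$ gives $\tr\Gamma H(e_1)=0$, and therefore $\tr\Gamma H(e_0)=\tr\Gamma^2>0$. If $e$ is isotropic and unrelated to $e_0$ and $e_1$, then $e_1+\sqrt t\,e\in\mathcal C$ for $t\ge0$, so $\tr\Gamma H(e)\ge0$. Every subspace of dimension larger than $9k^2$ contains such an $e\ne0$. The Hermitian form $\tr\Gamma H(e)$ thus has at most $9k^2$ negative eigenvalues. This form equals $|Qe|^2-|QRe|^2$ for $Q=(\Gamma^{1/2})^\T$.
\end{proof}

\begin{lemma}[Normal form]\label{lem:normal}
If a determinant $f$ of order $k$ is $\delta$-clear at $S$, there are $\Pi$ of corank at most $C$ and $G$ with $\|G\|\le3/\delta$ such that
$$f(S+\Pi Z\Pi)=f(S)\det(1-G\wh Z)\quad\text{for all }Z\in\Sym_n.$$
\end{lemma}
\begin{proof}
We have $f(S+Z)=f(S)\det(1-R\wh Z)$ with $R=-D_2L(S)^{-1}D_1$, and we may assume $\delta=3$. Replacing $Z$ by $\Pi Z\Pi$ amounts to replacing $R$ by $\wh\Pi R\wh\Pi$. If $n\le k$, take $\Pi=0$. Otherwise there is a nonzero isotropic vector, and Lemma \ref{lem:scale} gives a matrix $Q$.

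If $Q$ is invertible, then $QRQ^{-1}$ is a contraction on a subspace of bounded codimension. Choose $\wh\Pi$ to annihilate its orthogonal complement, and take $G=\wh\Pi QRQ^{-1}\wh\Pi$.

If not, $E=\ker Q$ is proper, and $R$ maps a subspace of bounded codimension in $E\otimes\C^n$ into $E\otimes\C^n$. Hence $\wh\Pi R\wh\Pi$ is block triangular for some $\Pi$ of bounded corank. The determinant then factors into two determinants of smaller order, each $3$-clear at $0$. Apply induction on $k$, and intersect the ranges of the three projections.
\end{proof}

\section{Least singular value bound}\label{sec:lsv}

The results of this section are deterministic and independent of the dimension.

\begin{theorem}\label{thm:loj}
Let $L$ be an $M$-bounded pencil of order $k$ with $\|L(0)^{-1}\|\le M$. There is a determinant $F\not\equiv0$ of order at most $C$ with the following property. If $\|Y\|\le M$ and $F$ is $1/M$-clear at $Y$, then $\|L(Y)^{-1}\|\le M^C$.
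\end{theorem}

We repeatedly use the identity $(1-UV)^{-1}=1+U(1-VU)^{-1}V$. After replacing $M$ by $M^3$, it reduces the theorem to the case $L(Y)=1-G\wh Y$ with $\|G\|\le M$. Call an operator $G$ \emph{$\gamma$-good} if the conclusion of the theorem holds for $1-G\wh Y$ with $C=\gamma$.

Let $\Omega$ be the space of skew-symmetric $k\times k$ matrices, with the norm $\|\cdot\|_2$. For $\omega\in\Omega$ put
$$G_\omega:=\omega G+(\omega G)^\T=\omega G-G^\T\omega.$$
Set $b:=10k^4$.

\subsection{The irreducible case}

\begin{lemma}\label{lem:irr}
Let $\|G\|\le2M$ and $\tau=M^{-\gamma}$ with $\gamma>0$. Assume $s_b(E^\perp GE)\ge\tau$ for all proper $E\subset\C^k$. Assume also that $\Omega=\Omega_0\oplus\Omega_1$, where $G_\omega=0$ on $\Omega_0$ and $s_b(G_\omega)\ge\tau$ for all unit $\omega\in\Omega_1$. Then $G$ is $C$-good, with $C$ depending only on $k$ and $\gamma$.
\end{lemma}
\begin{proof}
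Take $F(Y)=\det(1-G\wh Y)$. Suppose $\|Y\|\le M$ and $F$ is $1/M$-clear at $Y$. Let $\sigma$ be the least singular value of $1-\wh YG$. We assume that $\sigma$ is smaller than a large power of $1/M$ and derive a contradiction.

Put $R:=G(1-\wh YG)^{-1}$. Then $\det(1-R\wh Z)$ is $1/M$-clear at $0$. To a vector $w$ we associate
$$v=Gw,\qquad e=w-Yv,\qquad\beta(w):=v^\T w-w^\T v=v^\T e-e^\T v.$$
Thus $v=Re$, and $e$ is isotropic exactly when $\beta(w)=0$. With the bilinear pairing $\langle\omega,\beta\rangle=\sum\omega_{ij}\beta_{ij}$, the function $-\langle\omega,\beta(w)\rangle$ is the quadratic form with matrix $G_\omega$. In particular, $\beta$ takes values in the annihilator of $\Omega_0$ in $\Omega$, which has dimension $p:=\dim\Omega_1$.

\emph{Step 1: an isotropic approximate null vector.} Take a unit vector $w$ with $|e|=\sigma$, so that $\|\beta(w)\|_2\le4M\sigma$. We choose unit vectors $h_1,\ldots,h_p$ in turn. At step $j$, pick a unit $\omega\in\Omega_1$ annihilating $\beta(h_1),\ldots,\beta(h_{j-1})$. Require that the polarization of $\beta$ vanish on $(h_j,w)$ and on $(h_j,h_i)$ for $i<j$. These are at most $k^4$ linear conditions. On the resulting subspace, the form $G_\omega$ has norm at least $s_{2k^4+1}(G_\omega)\ge\tau$. By Takagi's factorization we can arrange $|\langle\omega,\beta(h_j)\rangle|\ge\tau$.

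Each $\beta(h_j)$ has norm at most $4M$ and distance at least $\tau$ from the span of its predecessors. These matrices form a basis of the annihilator of $\Omega_0$, and we can solve $\sum t_j^2\beta(h_j)=-\beta(w)$ with $|t_j|\le M^C\sqrt\sigma$. The vector $w_0:=w+\sum t_jh_j$ satisfies
$$\beta(w_0)=0,\qquad|e_0|\le M^C\sqrt\sigma,\qquad|v_0|\ge\frac{|w_0|-|e_0|}M\ge\frac1{2M}.$$

\emph{Step 2: an almost invariant subspace.} Apply Lemma \ref{lem:scale} to $R/(3M)$ and $e_0$. Normalize the eigenvalues of $Q$ as $1=q_1\ge\cdots\ge q_k$. From $|Qv_0|\le3M|Qe_0|$ we get $q_k\le M^C\sqrt\sigma$. For $k=1$ this is already a contradiction. Otherwise there is $j$ with $q_j>0$ and
$$q_{j+1}/q_j\le\lambda:=(M^C\sqrt\sigma)^{1/(k-1)}.$$
Let $E$ be spanned by the last $k-j$ eigenvectors of $Q$. For $e$ in a subspace of codimension at most $9k^2$ in $E\otimes\C^n$, we have $|E^\perp v|\le3M\lambda|e|$. The corresponding vectors $w=e+Yv$ satisfy
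$$|E^\perp w|\le3M^2\lambda|e|,\qquad|e|\le3M^2|w|.$$
So $|Ew|\ge|w|/2$, and the vectors $Ew$ fill a subspace of codimension at most $9k^2$ in $E\otimes\C^n$. On that subspace,
$$|E^\perp GEw|\le|E^\perp v|+2M|E^\perp w|\le M^C\lambda|Ew|.$$
Hence $\tau\le s_b(E^\perp GE)\le M^C\lambda$, which is a contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{thm:loj}}
We begin with two observations.

(a) If $G'$ is $\gamma$-good and $\|G-G'\|\le M^{-\gamma-2}$, then $G$ is $(\gamma+1)$-good. This follows from a Neumann series, with the same $F$.

(b) If $\|G\|\le M$, $\Pi$ has corank $O(1)$, and $\wh\Pi G\wh\Pi$ is $O(1)$-good, then $G$ is $O(1)$-good. To see this, multiply $F$ by $\det(1-G\wh Y)$, and suppose the product is $1/M$-clear at $Y$. With $Y'=\Pi Y\Pi$, we have $\|(1-G\wh{Y'})^{-1}\|\le M^C$. The matrix $T:=(1-G\wh{Y'})^{-1}(1-G\wh Y)$ has norm at most $M^C$, and all but $O(1)$ of its singular values equal $1$. By Lemma \ref{lem:basic}(ii), $|\det T|\ge M^{-C}$. So $\|T^{-1}\|\le M^C$, which proves (b).

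We argue by induction on $k$. By the induction hypothesis there is a constant $\gamma_1$ such that every operator which is block triangular with respect to a proper $E$, with blocks of norm at most $M$, is $\gamma_1$-good. (Multiply the determinants for the two diagonal blocks. For $k=1$ there is no proper $E$, and we take $\gamma_1=1$.) Put $\theta:=M^{-\gamma_1-2}$.

Suppose $s_{5k^2b}(E^\perp GE)\le\theta$ for some proper $E$. Then $\wh\Pi G\wh\Pi$ is within $\theta$ of such a triangular operator, for some $\Pi$ of bounded corank, and (a) and (b) finish the proof. We may therefore assume
\begin{equation}\label{eq:irr}
s_{5k^2b}(E^\perp GE)>\theta\quad\text{for all proper }E.
\end{equation}

Set $\tau_1:=k^{-1/2}(\theta/8M)^k$. Let $G'$ be any operator with $\|G'\|\le2M$ and $s_b(E^\perp G'E)\ge\theta/2$ for all proper $E$. We claim that, for unit $\omega\in\Omega$,
\begin{equation}\label{eq:nondeg}
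s_b(G'_\omega)\le\tau_1\quad\Longrightarrow\quad s_k(\omega)\ge\tau_1.
\end{equation}
Indeed, let $E$ be spanned by the last $k-j$ right singular vectors of $\omega$. The identity $\omega G'E=G'_\omega E+G'^\T\omega E$ gives
$$s_j(\omega)\theta/2\le s_b(\omega G'E)\le\tau_1+2Ms_{j+1}(\omega).$$
Since $s_1(\omega)\ge k^{-1/2}$, we obtain $s_j(\omega)\ge k^{-1/2}(\theta/8M)^{j-1}$ by induction on $j$.

Let $\gamma_2$ be the constant given by Lemma \ref{lem:irr} for a value $\tau=M^{-O(1)}\le\tau_1$. Put $\tau_2:=\tau_1\min(\theta/2,M^{-\gamma_2-2})$. If $s_b(G_\omega)\ge\tau_2$ for all unit $\omega$, then Lemma \ref{lem:irr} applies to $G$ with $\Omega_0=0$, and we are done.

Otherwise, fix a unit $\omega$ with $s_b(G_\omega)<\tau_2$. By \eqref{eq:nondeg}, $\|\omega^{-1}\|\le1/\tau_1$. Choose $\Pi$ of corank at most $2kb$ with $\|G_\omega\wh\Pi\|\le\tau_2$, and define
$$G':=\wh\Pi\big(G-\tfrac12\omega^{-1}G_\omega\big)\wh\Pi.$$
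Then $G'_\omega=0$ and $\|G'-\wh\Pi G\wh\Pi\|\le\tau_2/\tau_1$. As $G-\wh\Pi G\wh\Pi$ has rank at most $4k^2b$, \eqref{eq:irr} gives $s_b(E^\perp G'E)\ge\theta/2$ for all proper $E$.

If $\omega'$ is a unit vector orthogonal to $\omega$, some unit combination $t\omega+t'\omega'$ is singular. By \eqref{eq:nondeg}, $|t'|s_b(G'_{\omega'})>\tau_1$. Thus Lemma \ref{lem:irr} applies to $G'$ with $\Omega_0=\C\omega$ and $\Omega_1=\omega^\perp$, and $G'$ is $\gamma_2$-good. By (a) and (b), $G$ is $O(1)$-good. \qed

\subsection{An exchange inequality}

\begin{theorem}\label{thm:exchange}
Let $L$ be an $M$-bounded pencil of order $k$, let $f=\det L$, and let $r\ge1$. Assume $\|S-S'\|_2^2\le rM^2$, and that each of $L(S)$ and $L(S')$ has at most $r$ singular values below $1/M$. Then
$$|f(S)|\,\pi_r(L(S'))\le M^{Cr}f_{Cr}(S)\,\pi_r(L(S)).$$
\end{theorem}
\begin{proof}
Let $K,K'$ be the lifts of $L(S),L(S')$. Choose $\Pi$ of corank $O(r)$ which annihilates the top $r$ right singular vectors of $S-S'$ and satisfies
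\begin{equation}\label{eq:kill}
\wh\Pi D_2(L(S')+K')^{-1}K'=0.
\end{equation}
Then $Y:=\Pi(S-S')\Pi$ has norm at most $M$. Consider the pencil
$$L_1(W):=L(S'+\Pi W\Pi)+K'.$$
It is $M$-bounded, and $\|L_1(0)^{-1}\|\le M$. Apply Theorem \ref{thm:loj}, with a large fixed power of $M$ in place of $M$, and then apply Lemma \ref{lem:basic}(iv) to the resulting $F$. We obtain $Z$ with $\|Z\|\le M^{-3}/4$ and $\|L_1(Y+Z)^{-1}\|\le M^C$.

Since $L_1(Y)-L(S)$ has rank $O(r)$, the matrix $L_1(Y)$ has $O(r)$ singular values below $1/M$. By Lemma \ref{lem:rank}, we may replace $Z$ by a matrix of rank $O(r)$ and norm at most $1$, keeping the bound on the inverse.

Put $S'':=S'+\Pi(Y+Z)\Pi$. Then $\rank(S''-S)\le Cr$ and $\|S''-S\|_2^2\le CrM^2$. By Lemma \ref{lem:basic}(i),
\begin{equation}\label{eq:e1}
|f(S'')|\le M^{Cr}f_{Cr}(S).
\end{equation}
The matrix $T:=L_1(Y+Z)L_1(0)^{-1}$ satisfies $TK'=K'$ by \eqref{eq:kill}. Hence $TL(S')=L(S'')$, and \eqref{eq:lift} gives
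\begin{equation}\label{eq:e2}
|f(S'')|\ge|\det L_1(Y+Z)|\,\pi_r(L(S')).
\end{equation}
Finally, $J:=L_1(Y+Z)^{-1}(L(S)+K)-1$ has rank $O(r)$ and $\|J\|_2^2\le rM^C$. So $|\det(1+J)|\le\prod(1+s_j(J))\le M^{Cr}$, and by \eqref{eq:lift},
\begin{equation}\label{eq:e3}
|f(S)|\le M^{Cr}|\det L_1(Y+Z)|\,\pi_r(L(S)).
\end{equation}
The theorem follows from \eqref{eq:e1}--\eqref{eq:e3}.
\end{proof}

\section{Low rank perturbations of a random point}\label{sec:random}

Fix an integer $p$ and a number $\kappa\ge p$. Let $n=pN$, and index the coordinates by $[p]\times[N]$. For $J\subset[N]$, let $S_J$ be the principal block of $S$ indexed by $[p]\times J$; it has size $d=p|J|$.

Call a random real symmetric matrix $S$ \emph{diffuse} if $\E\|S\|_2^2\le\kappa N$ and, for every $J$, the block $\sqrt NS_J$ is independent of the other entries and has density at most $\kappa^{d^2}$. Densities and volumes refer to the $d_*:=d(d+1)/2$ entries on and above the diagonal. Constants in this section may depend on $k,p,\kappa$, but not on the pencil.

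\begin{theorem}\label{thm:local}
Let $S$ be diffuse and let $f$ be a determinant of order $k$. With probability $1-O(N^{-2})$, either $\|S\|_2^2>2\kappa N$, or
$$f_r(S)\le(2N/r)^{Cr}|f(S)|\quad\text{for all }1\le r\le N/(4k).$$
\end{theorem}

\subsection{Reduction to principal blocks}
Let $f^J(S)$ be the maximum of $|f(S+Z)|$ over $Z$ of norm at most $1$ supported on the block of $J$. For $2kr\le N$, we have
\begin{equation}\label{eq:blocks}
f_r(S)\le\Big(\frac{eN}{kr}\Big)^{2kr}\max_{|J|=2kr}f^J(S).
\end{equation}
To see this, let $\rank Z\le r$ and $\|Z\|\le1$. For $x\in\{0,1\}^N$, put $D_x=I_p\otimes\diag(x)$. The homogeneous parts of $f(S+\cdot)$ of degree larger than $kr$ vanish on matrices of rank at most $r$. Therefore
$$f(S+D_xZD_x)=\sum_{|J|\le2kr}c_J\prod_{i\in J}x_i.$$
By inclusion-exclusion, $|c_J|\le2^{|J|}f^J(S)$. Setting $x=(1,\ldots,1)$ gives \eqref{eq:blocks}.

\begin{lemma}\label{lem:bounded}
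Let $S$ be diffuse and $f\not\equiv0$. For fixed $r$ and $\beta$ there is $C$ such that $\Prob(f_r(S)\ge N^C|f(S)|)=O(N^{-\beta})$.
\end{lemma}
\begin{proof}
By \eqref{eq:blocks} and the union bound, it suffices to prove this for $f^J$ with $|J|=2kr$. By Markov's inequality we may assume $\|S\|_2\le t$, where $t$ is a large power of $N$. Condition on the entries outside $S_J$. Then $f(S)=g(S_J/t)$, where $g$ is almost surely a nonzero polynomial of bounded degree in a bounded number of variables. Let $\|g\|$ be its maximum modulus on $[-1,1]^{d_*}$, so $f^J(S)\le C\|g\|$. The set where $|g|\le u\|g\|$ has volume at most $Cu^c$ in this cube \cite{CW}, and $S_J/t$ has density at most $N^C$. Take $u$ to be a large power of $1/N$.
\end{proof}

\subsection{A volume estimate}

\begin{lemma}\label{lem:volume}
Given $k,\eps,H>0$, there are $C,c,d_0$ such that the following holds for $d\ge d_0$, $\eta>0$, $\|G\|\le H$ and $Y_0\in\Sym_d$. Let $\mathcal B$ be the set of real symmetric $Y$ for which $W=Y-Y_0$ satisfies $\|W\|_2^2\le Hd$, and $1-G\wh W$ has at least $\eps d$ singular values in $[0,\eta]$. Then $\mathcal B$ has volume at most $(C\eta^c)^{d^2}d^{-d_*/2}$.
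\end{lemma}
\begin{proof}
A Euclidean ball of radius $t\sqrt d$ and dimension $j\le d_*$ has volume at most $C^{d^2}t^jd^{-j/2}$. We may therefore assume that $\eta$ is small. We use induction on $k$. Put $\theta=\eta^\gamma$, with $\gamma\in(0,1)$ chosen at the end.

Let $Y\in\mathcal B$. At most $\eps d/(2k)$ singular values of $W$ exceed $C_1:=\sqrt{2kH/\eps}$. So there are subspaces $\mathcal N,\mathcal N'$ of dimension at least $\eps d/2$ with these properties.
\begin{itemize}
\item For $v\in\mathcal N$, we have $|(1-G\wh W)v|\le\eta|v|$, and $W$ has norm at most $C_1$ on the span of the columns of $v$.
\item For $u\in\mathcal N'$, we have $|(1-G\wh W)^*u|\le\eta|u|$ and $|\wh W^*G^*u|\le C_1|G^*u|$. In particular, $|G^*u|\ge c|u|$.
\end{itemize}

\emph{Case 1: for some unit $a\in\C^k$, we have $|va|\le\theta|v|$ on a subspace of $\mathcal N$ of dimension at least $\eps d/4$.} This cannot happen for $k=1$. At the cost of doubling $\theta$, take $a$ from a fixed net of size $(C/\theta)^{2k}$. Let $E$ be the hyperplane with $|E^\perp v|=|va|$. On the subspace in question,
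$$(1-EGE\wh W)Ev=E(1-G\wh W)v+EG\wh WE^\perp v$$
has norm at most $C\theta|Ev|$. The induction hypothesis applies to $EGE$. After a union bound over the net, these $Y$ have volume at most $(C\theta^c)^{d^2}d^{-d_*/2}$, provided $d_0$ is large.

\emph{Case 2: there is no such $a$.} Let $\mathcal R(v)\subset\R^d$ be spanned by the real and imaginary parts of the columns of $v$. Given $v$, the requirement $\mathcal R(v')\perp\mathcal R(v)$ imposes at most $2k^2$ linear conditions on $v'$. Put $q:=\lfloor\eps d/(100k^3)\rfloor$. We construct orthonormal $u_1,\ldots,u_q\in\mathcal N'$, and $v_1,\ldots,v_q\in\mathcal N$, such that the $2q$ spaces $\mathcal R(G^*u_i)$, $\mathcal R(v_j)$ are mutually orthogonal and
\begin{equation}\label{eq:gram}
|v_j|^2=k,\qquad v_j^*v_j\ge c\theta^{2k}.
\end{equation}
Each $v_j$ will be a sum of $k$ unit vectors $v^{(1)},\ldots,v^{(k)}\in\mathcal N$ with orthogonal spaces $\mathcal R$. We choose all vectors successively. At no step are there more than $6k^3q\le\eps d/4$ linear conditions. So, for any unit $a_i\in\C^k$, we can also require $|v^{(i)}a_i|>\theta$.

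Put $\Gamma_i=v^{(i)*}v^{(i)}$ and $x_i=\Gamma_ia_i/(a_i^*\Gamma_ia_i)^{1/2}$. Then $\Gamma_i\ge x_ix_i^*$, $|x_i|\le1$ and $a_i^*x_i>\theta$. Choosing $a_i$ orthogonal to $x_1,\ldots,x_{i-1}$, we get $|\det(x_1,\ldots,x_k)|\ge\theta^k$. Since $v_j^*v_j=\sum\Gamma_i$, this proves \eqref{eq:gram}.

Let $U_Y,V_Y$ be the $kd\times q$ matrices with columns $u_i$ and $v_j$, and put $\Phi_Y(Z):=U_Y^*G\wh ZV_Y$. The $(i,j)$ entry of $\Phi_Y(Z)$ is $\tr(ZT_{ij})$, where the $d\times d$ matrix $T_{ij}=v_j(G^*u_i)^*$ has $\|T_{ij}\|_2\ge c\theta^k$. Symmetrize the larger of the real and imaginary parts of $T_{ij}$, and normalize. By orthogonality of the spaces $\mathcal R$, this gives orthonormal real symmetric matrices $Z_{ij}$. The only nonzero entry of $\Phi_Y(Z_{ij})$ is the $(i,j)$ entry, and it has modulus at least $c\theta^k$. So $\Phi_Y$ is bounded below by $c\theta^k$ on a real subspace $\mathcal T_Y$ of dimension $q^2$.

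Partition the matrices of Case 2 into at most $(C\theta^{-k})^{4kdq}$ cells, in each of which $U_Y$ and $V_Y$ vary by at most $c'\theta^k$ in spectral norm. Fix a cell, and let $\Phi,\mathcal T$ belong to one of its members. For $Y,Y'$ in the cell, with $W'=Y'-Y_0$,
$$U_Y^*G(\wh Y-\wh{Y'})V_{Y'}=U_Y^*(1-G\wh{W'})V_{Y'}-U_Y^*(1-G\wh W)V_{Y'}$$
has spectral norm at most $C\eta$. Hence
$$\|\Phi(Y-Y')\|_2\le C\eta\sqrt d+Cc'\theta^k\|Y-Y'\|_2.$$
If $c'$ is small and $Y-Y'\in\mathcal T$, this forces $\|Y-Y'\|_2\le C\eta\theta^{-k}\sqrt d$. The same is true in the closure of the cell. By Fubini's theorem, the closure has volume at most $C^{d^2}(\eta\theta^{-k})^{q^2}d^{-d_*/2}$. The total volume in Case 2 is therefore at most
$$C^{d^2}\eta^{q^2}\theta^{-4k^2dq-kq^2}d^{-d_*/2}.$$
Since $q\ge cd$, a small constant $\gamma$ gives the claim.
\end{proof}

\subsection{Proof of Theorem \ref{thm:local}}
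Let $r_0$ be a large constant, let $r_0\le r\le N/(4k)$, and fix $J$ with $|J|=4kr$, so that $d=4pkr$. We claim that, outside an event of probability $(d/2n)^{d^2}$, the bound $\|S\|_2^2\le2\kappa N$ implies
\begin{equation}\label{eq:step}
f^J(S)\le(2N/r)^{Cr}f_r(S).
\end{equation}

Condition on the entries outside $S_J$. Put $t:=\sqrt{2\kappa N/d}\ge1$ and $Y:=S_J/t$, and write $f(S)=g(Y)$. Then $g$ is a determinant of order $k$ on $\Sym_d$. We may assume $g\not\equiv0$ and $\|Y\|_2^2\le d$.

By Lemma \ref{lem:basic}(iv), $g$ is $c$-clear at a point $Y_*$ with $\|Y_*\|\le1$. Parts (i) and (ii) of that lemma give
\begin{equation}\label{eq:upper}
f^J(S)\le\max_{\|Z\|\le1}|g(Y+Z)|\le C^d|g(Y_*)|.
\end{equation}
Let $\Pi$ and $G$ be given by Lemma \ref{lem:normal} for $g$ at $Y_*$, and put $L_*(Y):=1-G(\wh Y-\wh{Y_*})$. We have $\|G\|\le C$, and $Y_*,\Pi,G$ do not depend on $Y$.

Set $\eps:=1/(32pk^2)$. The density of $Y$ is at most $\kappa^{d^2}(t\sqrt N)^{d_*}$. By Lemma \ref{lem:volume}, the probability that $\|Y\|_2^2\le d$ and $L_*(Y)$ has at least $\eps d$ singular values in $[0,\eta]$ is at most $(C\eta^cn/d)^{d^2}$. We take $\eta$ to be a large fixed power of $d/2n$, so that this is at most $(d/2n)^{d^2}$.

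Work outside this event, and put $\delta=\eta^3/4$. Since $\det L_*(Y_*)=1$ and $\|Y_*-Y\|_2^2\le4d$, Lemma \ref{lem:basic}(i) gives $Z$ with $\|Z\|\le\delta$ and $|\det L_*(Y+Z)|\ge(\delta/4)^{kd}$. Lemma \ref{lem:rank}, with $M=1/\eta$, then gives $Z'$ with
$$\rank Z'\le4k\eps d=r/2,\qquad\|Z'\|\le1,\qquad|\det L_*(Y+Z')|\ge(\delta/8)^{kd}.$$
Put $Y':=Y_*+\Pi(Y+Z'-Y_*)\Pi$. Then $\rank(Y'-Y)\le r/2+C\le r$ and $\|Y'-Y\|_2^2\le Cr$. By the normal form and Lemma \ref{lem:basic}(i),
$$(\delta/8)^{kd}|g(Y_*)|\le|g(Y')|\le(Ct)^{kr}f_r(S).$$
Together with \eqref{eq:upper}, this proves \eqref{eq:step}.

There are at most $(2n/d)^{2d}$ sets $J$ for each $d$, and $\sum_{4\le d\le n}(d/2n)^{d^2-2d}=O(N^{-2})$. So we may assume \eqref{eq:step} for all $r$ and $J$. By \eqref{eq:blocks},
$$f_{2r}(S)\le(2N/r)^{Cr}f_r(S)\qquad(r_0\le r\le N/(4k)).$$
By Lemma \ref{lem:bounded}, we may also assume $f_{r_0}(S)\le N^C|f(S)|$. Iterate along $r_j=2^jr_0$. Since $\sum_{r_j\le r}r_j\log(2N/r_j)\le Cr\log(2N/r)$, the theorem follows. \qed

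\section{Completing the argument}\label{sec:complete}

\subsection{Linearization}
Take $p=2m$, and write $S^{a,b}$ for the $N\times N$ blocks of $S\in\Sym_{pN}$. Define a tuple $\mat x(S)$ by
$$x_i(S):=\begin{cases}S^{2i-1,2i},&|\rho_i|<1,\\ S^{2i,2i},&\rho_i=1,\\ S^{2i-1,2i}-S^{2i,2i-1},&\rho_i=-1.\end{cases}$$
Every tuple $\mat B_N$ with the symmetries of $\mat X_N$ equals $\mat x(S'_N)$ for some $S'_N$ with $\|S_N'\|_2\le C\max_i\|B_{N,i}\|_2$.

We also have $\mat X_N=\mat x(S_N)$ for a diffuse matrix $S_N$. For $\rho_i>-1$, place $X_{N,i}$ in the indicated block. For $\rho_i=-1$, let $S_N^{2i-1,2i}$ be $X_{N,i}/2$ plus an independent normalized GOE matrix; its mirror entries then have a bounded joint density after multiplication by $\sqrt N$. Fill the entries not yet determined by symmetry with independent Gaussians of variance $1/N$. Assumption \ref{ass} shows that $S_N$ is diffuse for some $\kappa$. By the law of large numbers, almost surely $\|S_N\|_2^2\le2\kappa N$ for large $N$.

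We now use Higman's linearization trick \cite{Hi}, which is the identity
$$\begin{bmatrix}1&-u\\0&1\end{bmatrix}\begin{bmatrix}w+uv&0\\0&1\end{bmatrix}\begin{bmatrix}1&0\\v&1\end{bmatrix}=\begin{bmatrix}w&-u\\v&1\end{bmatrix}.$$
Applying it repeatedly, we obtain matrices $U,V$ with polynomial entries and polynomial inverses such that $U\diag(P-z,1,\ldots,1)V$ has degree at most one in all variables. Substitute $\mat x(S)$ and $\mat A_N$. Each occurrence of $x_i$ or $x_i^\T$ contributes at most two blocks of $S$. Hence
\begin{equation}\label{eq:lin}
L_z(S):=U\diag\big(P(\mat x(S),\mat A_N)-z,1,\ldots,1\big)V
\end{equation}
is an $O(1)$-bounded pencil whose order $k$ depends only on $P$. The matrices $\mat A_N$ appear only in its constant term.

\subsection{Proof of Theorem \ref{thm:key}}
By Theorem \ref{thm:local}, the Borel--Cantelli lemma and Fubini's theorem, the following holds almost surely. For almost every $z$ and all large $N$, the determinant $f=\det L_z$ satisfies
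\begin{equation}\label{eq:as}
f_r(S_N)\le(2N/r)^{Cr}|f(S_N)|\qquad(1\le r\le N/(4k)).
\end{equation}
Fix such an outcome, for which also $\|S_N\|_2^2=O(N)$. The rest of the proof is deterministic.

Let $\mat B_N=\mat x(S_N')$ be admissible, and put $T_N:=P(\mat X_N,\mat A_N)$ and $T_N':=P(\mat B_N,\mat A_N)$. Refine the given subsequence so that Lemma \ref{lem:tame} applies to both sequences, with limits $\nu_z$ and $\nu_z'$. Fix a point $z$ at which that lemma and \eqref{eq:as} hold, and which is not an eigenvalue of any $T_N$. Constants may now depend on $z$ and on the sequences, but not on $N$ or on the parameter $\eta$ below.

For small $\eta>0$, put
$$\eps:=\nu_z([0,\eta])+\nu'_z([0,\eta])+\eta,\qquad r:=\lceil3\eps N\rceil.$$
Since the logarithm is integrable, $\eps\log(1/\eta)\to0$ as $\eta\to0$. For large $N$, each of $T_N-z$ and $T_N'-z$ has at most $\eps N$ singular values below $\eta$.

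At both substitutions, the matrices $U^{\pm1},V^{\pm1}$ are tame. Each of them therefore has at most $\eta N$ singular values below $\eta^C$. By Jensen's inequality, each of them also has $\pi_r\ge(r/2N)^{Cr}\ge\eta^{Cr}$. It follows from \eqref{eq:lin} that $L_z(S_N)$ and $L_z(S_N')$ each have at most $r$ singular values below $1/M$, where $M=\eta^{-C}$, and that
$$\pi_r(T_N-z)\ge\eta^{Cr}\pi_r(L_z(S_N)),\qquad\pi_r(L_z(S_N'))\ge\eta^{Cr}\pi_r(T_N'-z).$$
Moreover, $\|S_N-S_N'\|_2^2=O(N)\le rM^2$. For small $\eta$ we have $Cr\le N/(4k)$, so Theorem \ref{thm:exchange} and \eqref{eq:as} give
$$\pi_r(L_z(S_N))\ge\eta^{Cr}\pi_r(L_z(S_N')).$$
Combining these bounds, we find for large $N$ that
$$-\frac1N\log\pi_r(T_N-z)\le-\frac1N\log\pi_r(T_N'-z)+C\eps\log\frac1\eta.$$
Let $N\to\infty$ and then $\eta\to0$. By \eqref{eq:defect2}, $\Delta(z)\le\Delta'(z)$. \qed

\subsection{Proof of Theorem \ref{thm:lsv}}
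Write $\mat B_N=\mat x(S_N')$ and consider the pencil $Y\mapsto L_0(S_N'+Y)$. By \eqref{eq:lin}, its inverse at $Y=0$ has norm at most $N^{O(1)}$. Apply Theorem \ref{thm:loj} with $M=N^{C_1}$, where $C_1$ is large, and let $F$ be the resulting determinant.

The order of $F$ is bounded independently of $C_1$. By Lemmas \ref{lem:bounded} and \ref{lem:basic}(iii), $F$ is $N^{-C_2}$-clear at $S_N-S_N'$ with probability $1-O(N^{-\beta})$, where $C_2$ does not depend on $C_1$. Take $C_1\ge C_2$ so large that also $\|S_N-S_N'\|\le M$ with probability $1-O(N^{-\beta})$. On these events, $\|L_0(S_N)^{-1}\|\le M^C$ and $\|U\|,\|V\|\le M^C$. The theorem follows from \eqref{eq:lin}. \qed

\appendix
\section{Truncation and singular values}\label{app}

\begin{proof}[Proof of Lemma \ref{lem:sv}]
A matrix with $\|T\|_2^2\le KN$ is within rank $KN/t^2$ of a matrix of norm at most $t$. Consequently, on tuples satisfying such a bound, $\nu_P$ changes little in L\'evy distance, uniformly in $N$, under each of three operations: a small change of the coefficients of $P$; a perturbation of the matrices of rank at most $\eps N$; and a perturbation of squared Hilbert--Schmidt norm at most $\eps N$.

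It thus suffices to treat countably many $P$, and we may assume that $\mat A_N$ is bounded in norm. By the law of large numbers, we may also delete the diagonals and replace the atom variables by bounded centered ones. We then need only compare such a tuple with the Gaussian tuple having the same covariances.

Replace the pairs of mirror entries by Gaussian pairs one at a time. The spectral norms of all intermediate matrices have bounded moments, and are bounded by a constant with probability $1-o(1)$. In the expected normalized trace of a fixed word, the terms of degree at most two in the pair agree, and the other terms contribute $O(N^{-5/2})$. So the expected $*$-moments differ by $O(N^{-1/2})$, and the expected singular value measures are asymptotically equal. Changing the $i$-th rows and columns of the random matrices changes $P$ by a matrix of bounded rank. McDiarmid's inequality and the Borel--Cantelli lemma now give the almost sure statement.

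It remains to identify the Gaussian limit when $\mat A_N$ converges to $a$. We may take $X_{N,i}=\alpha_iW_i+\beta_iW_i^*$, where $W_i$ is the $(2i-1,2i)$ block of a GOE matrix of size $2mN$ whose off-diagonal entries have variance $1/N$. By \cite[Theorem 5.4.5]{AGZ}, this matrix is asymptotically free from the block matrix units and $I_{2m}\otimes\mat A_N$. The same holds for a GUE matrix, so the two joint limits agree. In the GUE case the $W_i$ are independent complex Ginibre matrices. By the same theorem, they converge to a free circular family which is free from $a$.
\end{proof}

\end{document}
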